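\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qn}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\HH{\mathbb H}
\def\PP{\mathcal P}
\def\T{\mathcal T}
\def\X{\mathcal X}
\def\til{\widetilde}

\begin{document}

\title{Failure of continuous extension for essential hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension $n$ there is a closed hyperbolic
$n$--manifold containing an embedded, $\pi_1$--injective, closed hyperbolic
$(n-1)$--manifold without the continuous extension property; in fact, some
geodesic rays of $\HH^{n-1}$ have no limit in the ideal boundary of $\HH^n$.
There is also a $\pi_1$--injective closed surface in which almost every ray
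converges, while the generic ray accumulates on the entire limit set.
\end{abstract}

\maketitle

Let $M$ be a closed hyperbolic $n$--manifold. Call a smoothly embedded closed
submanifold $N\subset M$ of dimension $k\ge 2$ {\em essential} if it is
$\pi_1$--injective and carries a hyperbolic metric of its own. Its universal
cover $\lambda=\HH^k$ then has an ideal sphere $S_\infty(\lambda)$, and there is
a proper Lipschitz embedding $i:\lambda\to\til M=\HH^n$. The model is a compact
leaf of a taut foliation of a $3$--manifold, and the question asked about
such leaves makes sense in all dimensions.

\begin{qn}\label{q}
Does $i$ extend continuously to a map $S_\infty(\lambda)\to S^{n-1}_\infty$?
Does it at least take every geodesic ray of $\lambda$ to a path which converges
to a point of $S^{n-1}_\infty$?
\end{qn}

For $n=3$ the answer is yes. The surface is quasi--Fuchsian or a virtual fiber,
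and the second case is the theorem of Cannon and Thurston (\cite{CT}). The
extension also exists for all Kleinian surface groups in $\HH^3$ (\cite{Mj}),
and for the noncompact leaves of many taut foliations (\cite{Fe}, \cite{FLT}).

Calegari (\cite{Ca}) showed that in any leaf of any taut foliation of a closed
hyperbolic $3$--manifold, {\em almost} every ray converges. His argument works
for all $k$ and $n$, as follows. Fix $o\in\HH^n$ and $\alpha>n-1$. The function
$e^{-\alpha d(o,i(x))}$ is integrable on $\lambda$, by comparison with the
Poincar\'e series of $\pi_1(M)$. Hence
$\int e^{-\alpha d(o,i\gamma(t))}e^t\,dt<\infty$ for almost every ray $\gamma$
from a basepoint. H\"older's inequality gives
$\int e^{-d(o,i\gamma(t))}dt<\infty$, so a tail of $i\gamma$ has finite visual
length as seen from $o$. Thus there is always a measurable equivariant map
$i_\partial:S_\infty(\lambda)\to S^{n-1}_\infty$.

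In the other direction, Baker and Riley (\cite{BR}) found a free subgroup of a
hyperbolic group whose inclusion has no continuous extension. Recently
Dular (\cite{Du}) found a surface subgroup of a convex cocompact group of
isometries of some $\HH^n$ with the same defect, and \cite{Fr} does this for a
free subgroup. Continuity can fail even though every ray converges: Halder, Mj
and Sardar (\cite{HMS}) show that this happens in many examples of
Baker--Riley type. We know of no earlier example of a geodesic ray in a
hyperbolic subgroup of a hyperbolic group which fails to converge. Nor do we know
of an earlier counterexample to either part of Question~\ref{q} in codimension
one, where $\lambda$ separates $\HH^n$ as it does in dimension $3$.

We show that both parts have a negative answer, even in codimension one. So in
high dimensions the word ``almost'' cannot be removed from Calegari's theorem.

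\begin{thm}\label{hyp}
There is an $n_0$ such that for every $n\ge n_0$, some closed hyperbolic
$n$--manifold contains a two--sided essential hypersurface with the following
property. For an uncountable dense set of directions in $\lambda=\HH^{n-1}$, the
image of the geodesic ray in that direction does not converge to a point of
$S^{n-1}_\infty$. In particular, $i$ has no continuous extension.
\end{thm}

For surfaces the failure can be total.

\begin{thm}\label{surf}
For every $n\ge n_0$, some closed hyperbolic $n$--manifold contains an essential
surface, with (infinite) limit set $\Lambda\subset S^{n-1}_\infty$, such that
\begin{enumerate}
\item for a residual set of directions in $\lambda=\HH^2$, the image of the
geodesic ray accumulates at every point of $\Lambda$;
\item the essential range of $i_\partial$ on every arc of $S_\infty(\lambda)$ is
all of $\Lambda$. So however it is altered on a null set, $i_\partial$ is
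continuous nowhere.
\end{enumerate}
\end{thm}

The main idea is this. If the elements of one free group conjugate pieces of a
second into the second, then the limit set of the first is contained in that of
the second. A chain of such inclusions lies behind the example of \cite{BR}. We
close the chain into a {\em cycle}, in the manner of Higman's group (\cite{Hi}).
All the limit sets are then equal, so a subsurface can have the same limit set as
the whole surface, and Baire's theorem produces the rays. We put this group into a
lattice by the method of Desgroseilliers and Haglund (\cite{DH}), which is also
used in \cite{Du} and \cite{Fr}. To reach codimension one we show that a free
subgroup, however distorted, can be enlarged to a hypersurface group in which it is
undistorted.

\medskip

We start with the group. Let $r=1001$. For each $j\in\Z/8\Z$ take alphabets
$X_j,Y_j,Z_j$, all disjoint, with $|X_j|=r$ and $|Y_j|=50r$. The alphabet $Z_j$ is
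a disjoint union of blocks $Z_c$ of $60r$ letters, one for each
$c\in X_{j+1}^{\pm1}$, so $|Z_j|=120r^2$. Write $X_0=\{u_1,\dots,u_r\}$ and
$X_4=\{v_1,\dots,v_r\}$. Let $G$ be generated by all these letters, with relations
\begin{align}
y&=D(y) && (y\in Y_j),\label{r1}\\
z&=D(z) && (z\in Z_j),\label{r2}\\
czc^{-1}&=D(c,z) && (c\in X_{j+1}^{\pm1},\ z\in Z_j\setminus Z_{c^{-1}}),\label{r3}\\
u_1v_1\cdots u_rv_r&=v_ru_r\cdots v_1u_1.\label{r4}
\end{align}
Here $D(y)$ is a positive word of length $19$ in $X_j$, $D(z)$ is a positive word
of length $19$ in $Y_j$, and $D(c,z)$ is a positive word of length $29$ in $Z_c$.

Following Wise (\cite{Wi}), we choose the words $D$ so that no two--letter word
occurs twice among their subwords. An Euler circuit in a complete directed graph
with loops gives a word of length $m^2$ in $m$ letters with no repeated
two--letter subword. We cut the words $D$ from such words, which is possible since
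$$19\cdot 50r\le r^2,\qquad 19\cdot120r^2\le(50r)^2,\qquad 29\cdot120r^2\le(60r)^2.$$
In a reduced product of the words $D^{\pm1}$ at most one letter cancels from each
end of each factor. So the words $D$ in any one alphabet freely generate a subgroup
of the free group on that alphabet.

Let $F_j$ be the free group on $X_j$. Relations (\ref{r1}) and (\ref{r2}) merely
exhibit $Y_j$ and $Z_j$ as free bases of subgroups of $F_j$. Let $\Sigma$ be the
group generated by $X_0\cup X_4$ with the single relation (\ref{r4}). It is the
fundamental group of the closed orientable surface of genus $r$, obtained by
identifying opposite sides of a $4r$--gon.

\begin{lem}\label{inj}
The groups $\Sigma$ and $F_j$ embed in $G$.
\end{lem}
\begin{proof}
Let $K_j$ be obtained from $F_j$ by adjoining $X_{j+1}$ and the relations
(\ref{r3}). For $c\in X_{j+1}$, the relations for $c$ and for $c^{-1}$ say together
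that $c$ conjugates the first of the following lists, term by term, to the second:
$$\bigl(z,\ D(c^{-1},z')\bigr),\qquad\bigl(D(c,z),\ z'\bigr)\qquad
(z\in Z_j\setminus Z_{c^{-1}},\ z'\in Z_j\setminus Z_c).$$
The first list consists of a free basis of a subgroup of $\langle Z_{c^{-1}}\rangle$
together with the remaining letters of $Z_j$, so it is a free basis of a subgroup of
$F_j$. The same holds for the second. Hence $K_j$ is a multiple HNN extension of
$F_j$, and $F_j$ embeds in it. Killing $F_j$ retracts $K_j$ to $F_{j+1}$. So $F_{j+1}$
embeds too, and $F_j\cap F_{j+1}=1$.

Let $j$ be odd. By the normal form theorem, $F_{j-1}$ and $F_{j+1}$ generate their
free product in $K_{j-1}*_{F_j}K_j$. They also generate their free product in
$\Sigma*F_2*F_6$, because $F_0$ and $F_4$ embed in $\Sigma$ by the Freiheitssatz. Now
$G$ is obtained from $\Sigma*F_2*F_6$ by amalgamating the four groups
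$K_{j-1}*_{F_j}K_j$ to it along these free products.
\end{proof}

\begin{defn}
A $2$--complex is {\em octagonal} if each face is attached along an edge path of
length $8$, and no vertex link contains a cycle of length less than $4$.
\end{defn}

Making each face a regular right--angled hyperbolic octagon gives a finite
octagonal complex a locally CAT$(-1)$ metric, by the link condition
(\cite[II.5]{BH}). So its fundamental group is hyperbolic.

\begin{lem}\label{oct}
$G$ is the fundamental group of a finite octagonal complex $\X$.
\end{lem}
\begin{proof}
We cut the faces of the presentation complex along diagonals, much as in
\cite{Wi}. In a relation (\ref{r1})--(\ref{r3}) the left side has length
$\ell\in\{1,3\}$ and the right side has length $5\ell+14$. Number the vertices
along each side from $0$. For $0\le s\le\ell$, join vertex $s$ of the left side to
vertex $5s+7$ of the right side. This cuts the face into octagons.

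The face (\ref{r4}) has $4r\equiv2\pmod 6$ sides. At each of the two vertices
where the two sides of the relation meet, draw a diagonal cutting off an octagon.
Then cut the rest into octagons in any way.

Call a corner of an original face {\em ordinary} if it lies between consecutive
letters of a word $D$, or of one side of (\ref{r4}). In the link, an ordinary corner
joins the head of a generator to the tail of a generator of the same kind ($X$, $Y$ or
$Z$), and no two ordinary corners have the same endpoints. Every other corner joins
generators of different kinds, or two distinct heads, or two distinct tails. Moreover
every other corner is met by a diagonal, so it becomes a path of length at least $2$
in the link of $\X$.

No corner is a loop. If two corners have the same endpoints then neither is ordinary,
so they make a cycle of length at least $4$. The ordinary corners form a bipartite
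graph, so a cycle of three corners also has length at least $4$.
\end{proof}

\begin{lem}\label{full}
The limit set of each $F_j$ in $\partial G$ is all of $\partial G$.
\end{lem}
\begin{proof}
Let $\Lambda_j$ be this limit set. By (\ref{r3}), if $c,c'\in X_{j+1}^{\pm1}$ and
$c'\ne c^{-1}$, then $c\langle Z_{c'}\rangle c^{-1}\subset\langle Z_c\rangle$. So if
$w=c_1\cdots c_m$ is a nontrivial reduced word in $X_{j+1}^{\pm1}$ and $z\in Z_{c_m}$,
induction gives $wzw^{-1}\in\langle Z_{c_1}\rangle\subset F_j$.

Thus $w\langle z\rangle$ is a quasigeodesic through $w$ with both endpoints in
$\Lambda_j$. Its constants are uniform, since there are only finitely many $z$. If a
sequence of such $w$ converges to $\xi\in\partial G$, then one can choose an endpoint of
each quasigeodesic so that these also converge to $\xi$. Hence
$\Lambda_{j+1}\subset\Lambda_j$.

The indices are cyclic, so all the $\Lambda_j$ are equal. This nonempty closed set is
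invariant under every $F_j$, hence under $G$, so it is $\partial G$.
\end{proof}

Next we put $G$ into a lattice. For $n\ge 2$ give $\R^{n+1}$ the bilinear form with
$$\langle e_s,e_s\rangle=2,\qquad\langle e_s,e_t\rangle=-\sqrt2\quad(s\ne t).$$
Its eigenvalues are $2+\sqrt2$, with multiplicity $n$, and $2-n\sqrt2$. So it has
signature $(n,1)$ and its Galois conjugate is positive definite. Its automorphisms
over $\Z[\sqrt2]$ which preserve $\HH^n$ therefore form a cocompact arithmetic lattice
of the standard type. Fix a torsion--free subgroup $\Gamma$ of finite index in this
lattice.

The lattice contains the reflections $x\mapsto x-\langle x,e_s\rangle e_s$. They
generate the Coxeter group $W$ of rank $n+1$ in which the product of any two distinct
generators has order $4$, and $W$ has a fundamental polyhedron with $n+1$ sides
(\cite{Vi}). So $W$ is geometrically finite. It has no parabolics, so it is convex
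cocompact (\cite{Bo}).

Recall that a subgroup $A$ is {\em separable} if it is an intersection of subgroups of
finite index. In that case, given finitely many double cosets $AgA\ne A$, some subgroup
of finite index contains $A$ and misses them all. We use two theorems on separability.
If the fundamental group of a compact nonpositively curved cube complex is hyperbolic,
then its quasiconvex subgroups are separable (\cite{Ag}, \cite{HW}). This applies to
$G$, since each octagon can be cut into eight squares. Also, convex cocompact subgroups
of $\Gamma$ are separable (\cite{BHW}).

The next lemma is essentially due to \cite{DH}. We include a proof because we need this
particular Coxeter group.

\begin{lem}\label{lattice}
There is an $n_0\ge5$ such that for $n\ge n_0$, a subgroup $G_0$ of finite index in $G$
embeds in $\Gamma$ as a convex cocompact group with connected domain of discontinuity.
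\end{lem}
\begin{proof}
Consider the equivalence relation on the edges of $\til\X$ generated by being alternate
sides of a face, and call the classes {\em walls}. Given an edge $e$, build a tree of
octagons as follows. Attach to $e$ a copy of each face containing it. To each side
alternate with $e$ in these copies attach a copy of every other face containing that
side, and continue in this way.

Each vertex of this complex lies on exactly one edge of the wall of $e$, and its link is
the star of that edge in the link of $\til\X$. Links have no cycles of length less than
$4$, so a nonbacktracking path which leaves such a star and returns has angular length
at least $\pi$. Hence the map to $\til\X$ is a local isometry, and so an embedding with
convex image (\cite[II.4.14]{BH}). It follows that
\begin{enumerate}
\item[(a)] distinct edges of a wall are disjoint;
\item[(b)] if $e_1e_2e_3$ is an edge path, and $e_1,e_3$ belong to a wall which does not
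contain $e_2$, then the path runs along the boundary of a face.
\end{enumerate}
For (b), note that $e_2$ lies in the tree of octagons by convexity, and apply (a).

The stabilizer of a wall acts cocompactly on its tree of octagons, so it is quasiconvex
and hence separable. The elements which move the wall to within one edge of itself form
finitely many double cosets of the stabilizer, and there are finitely many orbits of
walls. So there is a normal subgroup $G_1$ of finite index in $G$, each element of which
either preserves a given wall or moves it at least two edges away from itself.

Color each edge by the $G_1$--orbit of its wall. By (a), the edges at a vertex have
distinct colors. The boundary of each face is colored $(st)^4$ with $s\ne t$. By (b),
and since a corner lies in only one face, every path colored $stst$ with $s\ne t$ runs
halfway around a face.

Choose $\nu\ge3$ at least the number of colors, let $n\ge n_0=\nu+2$, and identify the
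colors with some of the first $\nu$ generators of $W$. Fix a vertex $v$. Reading the
colors along a path from $v$ to $gv$ defines a homomorphism $\rho:G_1\to W$.

By a theorem of Tits (\cite[3.4.2]{Da}), a word in the generators of $W$ has minimal
length unless moves $stst\to tsts$ turn it into a word with two equal adjacent letters.
Each move is realized by pushing the path across a face, and equal adjacent letters mean
that the path backtracks. So shortest edge paths give words of minimal length, and the
length of $\rho(g)$ is the edge distance from $v$ to $gv$. Thus $\rho$ is an injective
quasi--isometric embedding, and its image is convex cocompact.

Let $G_0=\rho^{-1}(\Gamma)$. It preserves a copy of $\HH^{\nu-1}$, so its limit set lies
in a sphere of codimension at least $3$ and does not separate $S^{n-1}_\infty$.
\end{proof}

From now on regard $G_0$ as a subgroup of $\Gamma$, and let $\Lambda\cong\partial G$ be
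its limit set. By Lemma~\ref{full}, the finitely generated group $F=F_0\cap G_0$ also has
limit set $\Lambda$. It has infinite index in both of the groups
$$H_1=\Sigma\cap G_0,\qquad H_2=\langle X_0,v_1\rangle\cap G_0.$$
By Lemma~\ref{inj} and the Freiheitssatz, $H_1$ is a closed surface group and $H_2$ is
free of finite rank.

\begin{lem}\label{rays}
Let $H=H_1$ act cocompactly on $E=\HH^2$ as a Fuchsian group, or let $H=H_2$ act on a
Cayley tree $E$. Let $i:E\to\HH^n$ be continuous and equivariant, and let $\gamma_\theta$
be the ray from a basepoint $p$ to $\theta\in\partial E$. Then for a residual set of
$\theta$, the path $i\gamma_\theta$ accumulates at every point of $\Lambda$.
\end{lem}
\begin{proof}
Let $O$ be an open subset of $\HH^n\cup S^{n-1}_\infty$ which meets $\Lambda$. The set of
$\theta$ for which $i\gamma_\theta$ enters $O$ is open. It is enough to show that it is
dense, since we can then let $O$ range over a countable basis.

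Let $I\subset\partial E$ be open and nonempty. Since $F$ is finitely generated and of
infinite index, its limit set in $\partial E$ is a proper closed subset. So some
$h\in H$ moves this set into $I$. In $\HH^n$, on the other hand, $i(hFp)$ accumulates on
all of $h\Lambda=\Lambda$. Hence infinitely many points of $hFp$ are mapped into $O$. All
but finitely many of them lie on rays $\gamma_\theta$ with $\theta\in I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surf}]
The inclusion $H_1\subset\Gamma$ is induced by a map of a closed surface to
$M=\HH^n/\Gamma$. Since $n\ge5$, we can take this map to be an embedding. Its limit set is
$\Lambda$, and (1) is Lemma~\ref{rays}.

For (2), let $I$ be an open arc whose complement $I'$ has positive length. Write $R(I)$
and $R(I')$ for the essential ranges of $i_\partial$ on these arcs. They are nonempty
closed subsets of $\Lambda$. Choose $x\in R(I')$, and choose $h$ as in the proof of
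Lemma~\ref{rays}. Then $I'$ is a compact subset of the domain of discontinuity of
$hFh^{-1}$ in the circle, so $fI'\subset I$ for all but finitely many $f\in hFh^{-1}$. For
these $f$, equivariance gives $fx\in R(I)$. But the orbit of $x$ under the nonelementary
group $hFh^{-1}$ accumulates at every point of its limit set $\Lambda$.
\end{proof}

We turn to hypersurfaces. Call a totally geodesic subspace $L\subset\HH^n$ {\em rational}
if it is cut out by a linear subspace defined over $\Q(\sqrt2)$. Rational hyperplanes are
dense among all hyperplanes. If $L$ is rational, then the elements of $\Gamma$ which fix
its orthogonal complement in $\R^{n+1}$ pointwise act cocompactly on $L$. In particular,
the $\Gamma$--translates of $L$ are locally finite.

\begin{defn}
A {\em configuration} $(J,\PP)$ is a convex cocompact subgroup $J\subset\Gamma$ together
with a $J$--invariant set $\PP$ of rational hyperplanes, co--oriented in a $J$--invariant
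way, such that
\begin{enumerate}
\item there are finitely many orbits of hyperplanes, and of crossing pairs;
\item the {\em crossing graph}, which has a vertex for each hyperplane and an edge for
each crossing pair, is a forest.
\end{enumerate}
The intersection of a crossing pair is a {\em seam}. A hyperplane or seam is {\em closed}
if its stabilizer in $J$ acts cocompactly on it.
\end{defn}

A forest has no triangles. So a seam meets no other seam, and no hyperplane of $\PP$
except the two which contain it.

We close up seams and hyperplanes one at a time, by a combination argument of the kind
found in \cite{Gi} and \cite{BC}. Let $\pi_L$ denote orthogonal projection to a totally
geodesic subspace $L$. We need three standard facts, in which $\delta>0$ is a universal
constant.
\begin{enumerate}
\item[(i)] If $d(\pi_Lx,\pi_Ly)\ge\delta$, then the segment $[x,y]$ passes within $\delta$
of $\pi_Lx$ and of $\pi_Ly$.
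\item[(ii)] If $d(\pi_Lx,\pi_LL')\ge\delta$, then $d(\pi_{L'}x,\pi_{L'}L)\le\delta$.
\item[(iii)] If $A,B$ are subgroups of $\Gamma$, then a set within bounded distance of both
$Ao$ and $Bo$ is within bounded distance of $(A\cap B)o$.
\end{enumerate}
Fact (ii) follows by applying (i) to $[x,\pi_{L'}x]$, and (iii) is the pigeonhole
principle.

\begin{lem}\label{enlarge}
Let $(J,\PP)$ be a configuration, and let $C$ be a $J$--invariant convex set with $C/J$
compact which meets every hyperplane and seam. Let $L$ be a seam or, if all seams are
closed, a hyperplane of $\PP$. Then there is a configuration $(J^*,\PP^*)$ with
$J\subset J^*$ and $\PP^*=J^*\PP$ in which $L$ is closed. Every crossing pair of $\PP^*$ is
a translate of one of $\PP$, and every hyperplane of $\PP^*\setminus\PP$ is disjoint from
$C$.
\end{lem}
\begin{proof}
Choose $o\in L\cap C$ and write $\pi=\pi_L$. Let $\PP_L$ consist of the one or two
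hyperplanes of $\PP$ containing $L$. Let $\Gamma_L$ be the stabilizer in $\Gamma$ of the
co--oriented set $\PP_L$. It acts cocompactly on $L$, and $A=J\cap\Gamma_L$ is the
stabilizer of $L$ in $J$.

We claim there is an $R$ such that $\pi$ maps all of the following to within $R-2\delta$
of $Ao$: the set $C$, the hyperplanes of $\PP\setminus\PP_L$, and the subspaces $gL$ with
$g\in J\setminus A$.

If $x\in C$, then $[x,o]\subset C$ passes within $\delta$ of $\pi x$. So $\pi C$ is within
bounded distance of both $Jo$ and $\Gamma_Lo$, and hence of $Ao$. Now let $Q$ be one of the
listed subspaces, and choose $x\in Q\cap C$. By (i), either $\pi Q$ lies within $\delta$ of
$\pi x$, or $Q$ passes within $\delta$ of $\pi x$. By local finiteness, only finitely many
$A$--orbits of subspaces $Q$ are of the second kind, so we can treat these one at a time.

For such a $Q$, facts (i) and (iii) show that $\pi Q$ is within bounded distance of an orbit
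of the stabilizer of $Q$ in $\Gamma_L$. If $Q\cap L=\emptyset$ this stabilizer is trivial,
since the axis of a nontrivial element would lie in both $Q$ and $L$. Otherwise $Q$ and $L$
are crossing hyperplanes, and the orbit is within bounded distance of the seam $Q\cap L$.
This seam is closed, so a subgroup of $A$ acts cocompactly on it. This proves the claim.

Let $U=\{x: d(\pi x,Ao)>R\}$, and let $V$ be its complement. Then $V$ contains $C$ and every
hyperplane of $\PP\setminus\PP_L$. If $x\in U$ and $g\in J\setminus A$, then (ii) with
$L'=g^{-1}L$ shows that $\pi(gx)$ is within $\delta$ of $\pi(gL)$. Hence
\begin{equation}\label{ping}
gU\subset V\qquad(g\in J\setminus A).
\end{equation}
The $b\in\Gamma_L$ with $d(Ao,bAo)\le2R+\delta$ form finitely many double cosets of $A$.
Since $J$ is separable in $\Gamma$, the group $A$ is separable in $\Gamma_L$. So there is a
subgroup $B\supset A$ of finite index in $\Gamma_L$ such that
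\begin{equation}\label{pong}
d(\pi V,\pi(bV))\ge\delta,\quad\text{and hence}\quad bV\subset U\qquad(b\in B\setminus A).
\end{equation}

Put $J^*=\langle J,B\rangle$. Call $\beta=b_1g_1b_2\cdots g_{m-1}b_m$ {\em reduced} if
$m\ge1$, all $b_j\in B\setminus A$ and all $g_j\in J\setminus A$. By (\ref{ping}) and
(\ref{pong}), such a $\beta$ maps $V$ into $U$. So it moves $C$ off itself and does not lie
in $J$. Hence $J^*=J*_AB$.

Next we show that $J^*$ is convex cocompact. An element outside $J$ has the form
$\phi=g_0\beta g_m$ with $\beta$ reduced and $g_0,g_m\in J$. Let
$\phi_j=g_0b_1\cdots b_{j-1}g_{j-1}$ for $1\le j\le m$. Both $\phi_j^{-1}o$ and
$(\phi_jb_j)^{-1}\phi o$ lie in $V$. So by (\ref{pong}) and (i), the segment $[o,\phi o]$
contains a point within $R+\delta$ of $\phi_jAo$ and a point within $R+\delta$ of
$\phi_jb_jAo$. List $o$, then these $2m$ points, then $\phi o$. Consecutive points of the
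list are within $R+\delta$ of a common translate of $C$ or of $L$. By convexity the whole
segment is within $R+\delta$ of $J^*(C\cup L)$, which is within bounded distance of $J^*o$.
So this orbit is quasiconvex.

It remains to understand $\PP^*$. Observe that
\begin{equation}\label{alt}
\text{if $\beta$ is reduced and $Q\in\PP$, then $\beta Q\in\PP_L$ or $\beta Q\subset U$.}
\end{equation}
Indeed, if $Q\notin\PP_L$ then $Q\subset V$. If $Q\in\PP_L$ then $b_mQ\in\PP_L$, and for
$m>1$ we apply induction to the hyperplane $g_{m-1}b_mQ\in\PP$. It follows from (\ref{alt})
that the hyperplanes of $\PP^*\setminus\PP$ lie in $JU$, and so miss $C$.

Root the Bass--Serre tree of $J*_AB$ at the vertex $J$, and enumerate the cosets $\phi J$ so
that each comes after its ancestors. Build $\PP^*$ by adding the copies $\phi\PP$ in this
order. For $\phi J\ne J$ we can take $\phi=g_0\beta$ with $\beta$ reduced. Then $\phi\PP_L$
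belongs, with the same co--orientations, to the earlier copy $\phi b_m^{-1}\PP$. The other
hyperplanes of $\phi\PP$ lie in $\phi V$. No earlier coset is a descendant of $\phi J$, so
every earlier copy has the form $\phi\beta'\PP$ with $\beta'$ reduced. By (\ref{alt}), all
earlier hyperplanes outside $\phi\PP_L$ therefore lie in $\phi U$.

So each step glues a copy of the crossing graph of $\PP$ to the previous crossing graph
along a single vertex or a single edge, and creates no other crossings or coincidences. The
crossing graph remains a forest, the co--orientations are consistent, and every crossing
pair lies in one copy of $\PP$. Finally $L$ is closed, because $B\subset J^*$.
\end{proof}

\begin{lem}\label{close}
Let $n\ge4$, let $J_0\subset\Gamma$ be convex cocompact with nonempty connected domain of
discontinuity $\Omega$, and let $H\subset J_0$ be free of finite rank. Then some finite cover
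of $\HH^n/\Gamma$ contains a two--sided essential hypersurface $N$ such that $H$ is a
quasi--isometrically embedded subgroup of $\pi_1(N)$.
\end{lem}
\begin{proof}
The manifold $\Omega/J_0$ is conformally flat of dimension at least $3$, and its fundamental
group maps onto $J_0$. Choose a small round ball in it. Attach disjoint smooth arcs
orthogonally to the outside of the ball, so that the resulting loops map to a free basis of
$H$. Cover each arc by a chain of round balls: on a lift to $\Omega$, take centers a small
distance $\epsilon$ apart, endpoints included, and radii $2\epsilon/3$. Any two of the closed
balls are now either disjoint or have transversely crossing boundaries, and their nerve is a
subdivided rose. These conditions are open, so we may assume that the lifted spheres bound
rational hyperplanes.

Let $\PP_0$ be the set of these hyperplanes, co--oriented away from the balls. Its crossing
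graph is the covering of the rose associated to the homomorphism from the fundamental group
of the rose to $J_0$. This homomorphism is injective, with image $H$. So the crossing graph
is a forest, and $H$ acts freely and cocompactly on one component $\T$. Thus $(J_0,\PP_0)$ is
a configuration. Let $C_0$ be a closed metric neighborhood of the convex hull of the limit
set of $J_0$, so large that its interior meets every hyperplane and seam.

Apply Lemma~\ref{enlarge} once for each orbit of seams, and then once for each orbit of
hyperplanes, always with $C\supset C_0$. No new orbits are created. We obtain a configuration
$(J,\PP)$ in which every hyperplane is closed, and in which the hyperplanes outside $\PP_0$
miss $C_0$.

The seams cut the hyperplanes into convex {\em pieces}, and four pieces meet along each seam
$P\cap Q$. Glue the piece of $P$ on the positive side of $Q$ to the piece of $Q$ on the
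positive side of $P$, and glue the other two pieces to each other. The result is a hyperbolic
$(n-1)$--manifold $\widehat N$ on which $J$ acts freely, properly and cocompactly. In
particular it is complete. A nonbacktracking chain of adjacent pieces gives a nonbacktracking
path in the crossing graph, so it cannot close up. Hence each component of $\widehat N$ is
simply connected, and is isometric to $\HH^{n-1}$.

For $P\in\T$, consider the points of $P$ which are interior to $C_0$ and strictly on the
positive side of every neighbor of $P$ in $\T$. They form a convex set which meets no seam, so
they lie in a single piece. The closed negative half--spaces of distinct neighbors of $P$ are
disjoint, so this piece abuts $P\cap Q$ for every neighbor $Q$. These pieces are therefore
glued to each other in the pattern of $\T$, and lie in an $H$--invariant component $\lambda$ of
$\widehat N$. Let $N$ be the quotient of $\lambda$ by its stabilizer in $J$. It is a closed
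hyperbolic manifold, and $H\subset\pi_1(N)\subset\Gamma$.

By compactness, distinct seams in $\lambda$ are a definite distance apart. A path in $\lambda$
between the chosen pieces of $P$ and $hP$ crosses at least $d_\T(P,hP)$ distinct seams. So
$H$ is quasi--isometrically embedded in $\pi_1(N)$.

The map $\widehat N\to\HH^n$ is injective, except that it covers each seam twice. There the two
sheets bound opposite quadrants. Rounding these corners equivariantly gives a smooth embedding,
which is two--sided because the gluing respects the co--orientations. So $N$ embeds in
$\HH^n/J$. Since $J$ is separable, every compact subset of $\HH^n/J$ embeds in a finite cover
of $\HH^n/\Gamma$ (\cite{Sc}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
Apply Lemma~\ref{close} with $J_0=G_0$ and $H=H_2$. The Cayley tree of $H_2$ maps to $\lambda$
by an equivariant quasi--isometric embedding. So its rays stay a bounded distance from geodesic
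rays of $\lambda$, and distinct ends give distinct directions. By Lemma~\ref{rays}, and since
$i$ is Lipschitz, uncountably many of these geodesic rays have images which accumulate on all
of $\Lambda$. The set of points of $S_\infty(\lambda)$ whose rays fail to converge is invariant
under the cocompact group $\pi_1(N)$, so it is dense.
\end{proof}

\begin{rmk}
Before its corners are rounded, $N$ is totally geodesic except for bending along finitely many
disjoint closed hypersurfaces. So $\pi_1(N)\to\mathrm{Isom}(\HH^n)$ is a bending deformation of
a cocompact lattice in $\mathrm{Isom}(\HH^{n-1})$, in the sense of \cite{JM}. It is discrete and
faithful and has no parabolics. But $N$ is neither quasi--Fuchsian nor a virtual fiber, since in
either case there would be a continuous extension (see \cite{Mi} for fibers).
\end{rmk}

\begin{rmk}
Arithmetic and separability are needed only to get into a manifold. Lemmas~\ref{inj}--\ref{full}
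and the proof of Lemma~\ref{rays} already show that the generic geodesic ray of the free group
$\langle X_0,v_1\rangle$ accumulates on all of $\partial G$. Note also that $F_0$ has full limit
set although it is far from normal: it meets $v_1F_0v_1^{-1}$ trivially.
\end{rmk}

\begin{rmk}
Our hypersurface is a single compact leaf. We do not construct a foliation all of whose leaves
are hyperbolic, and nothing here bears on noncompact leaves in dimension $3$. The number $n_0$
comes from separability and we have not estimated it. However, Lemma~\ref{close} holds for all
$n\ge4$. So to lower $n_0$ in Theorem~\ref{hyp} it is enough to find a free group with a
nonconvergent ray inside a group $J_0$ as in that lemma.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol,
D. Groves and J. Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

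\bibitem{BC} M. Baker and D. Cooper, {\em A combination theorem for convex hyperbolic
manifolds, with applications to surfaces in $3$--manifolds}, J. Topol. {\bf 1} (2008), 603--642.

\bibitem{BR} O. Baker and T. Riley, {\em Cannon--Thurston maps do not always exist},
Forum Math. Sigma {\bf 1} (2013), e3.

\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, {\em Hyperplane sections in arithmetic
hyperbolic manifolds}, J. London Math. Soc. {\bf 83} (2011), 431--448.

\bibitem{Bo} B. Bowditch, {\em Geometrical finiteness for hyperbolic groups},
J. Funct. Anal. {\bf 113} (1993), 245--317.

\bibitem{BH} M. Bridson and A. Haefliger, {\em Metric spaces of non--positive curvature},
Springer, 1999.

\bibitem{Ca} D. Calegari, {\em Almost continuous extension for taut foliations},
Math. Res. Lett. {\bf 8} (2001), 637--640.

\bibitem{CT} J. Cannon and W. Thurston, {\em Group invariant Peano curves},
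Geom. Topol. {\bf 11} (2007), 1315--1355.

\bibitem{Da} M. Davis, {\em The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DH} M. Desgroseilliers and F. Haglund, {\em On some convex cocompact groups in real
hyperbolic space}, Geom. Topol. {\bf 17} (2013), 2431--2484.

\bibitem{Du} B. Dular, {\em A surface--group action on real--hyperbolic space with no
Cannon--Thurston map}, arXiv:2611.03855.

\bibitem{Fe} S. Fenley, {\em Geometry of foliations and flows I: almost transverse
pseudo--Anosov flows and asymptotic behavior of foliations}, J. Differential Geom. {\bf 81}
(2009), 1--89.

\bibitem{FLT} S. Fenley, M. Landry and S. Taylor, {\em Simultaneous universal circles and
continuous extension}, arXiv:2607.05703.

\bibitem{Gi} R. Gitik, {\em Ping--pong on negatively curved groups},
J. Algebra {\bf 217} (1999), 65--72.

\bibitem{HW} F. Haglund and D. Wise, {\em Special cube complexes},
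Geom. Funct. Anal. {\bf 17} (2008), 1551--1620.

\bibitem{HMS} R. Halder, M. Mj and P. Sardar, {\em Landing rays and ray Cannon--Thurston maps},
arXiv:2503.17815.

\bibitem{Hi} G. Higman, {\em A finitely generated infinite simple group},
J. London Math. Soc. {\bf 26} (1951), 61--64.

\bibitem{JM} D. Johnson and J. Millson, {\em Deformation spaces associated to compact hyperbolic
manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987, 48--106.

\bibitem{Mi} M. Mitra, {\em Cannon--Thurston maps for hyperbolic group extensions},
Topology {\bf 37} (1998), 527--538.

\bibitem{Mj} M. Mj, {\em Cannon--Thurston maps for surface groups},
Ann. of Math. {\bf 179} (2014), 1--80.

\bibitem{Sc} P. Scott, {\em Subgroups of surface groups are almost geometric},
J. London Math. Soc. {\bf 17} (1978), 555--565.

\bibitem{Vi} E. Vinberg, {\em Hyperbolic reflection groups},
Russian Math. Surveys {\bf 40} (1985), 31--75.

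\bibitem{Wi} D. Wise, {\em Incoherent negatively curved groups},
Proc. Amer. Math. Soc. {\bf 126} (1998), 957--964.

\bibitem{Fr} {\em A real hyperbolic convex cocompact group with a free subgroup without
Cannon--Thurston map and another free subgroup with proper conjugation}, preprint,
arXiv:2612.12693.

\end{thebibliography}

\end{document}
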